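\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,mathtools}
\usepackage[hidelinks]{hyperref}
\usepackage[left=25mm,right=25mm,top=38mm,bottom=34mm]{geometry}
\newcommand{\spa}{\medskip}
\newcommand{\mr}{\mathrm}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\Hod}{M_{\mr{Hod}}}
\newcommand{\Dol}{M_{\mr{Dol}}}
\newcommand{\dR}{M_{\mr{dR}}}
\newcommand{\rad}{\mr{rad}}
\newtheorem{theo}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lemm}[subsubsection]{Lemma}
\newtheorem{coro}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[subsubsection]{Definition}
\newtheorem{nota}[subsubsection]{Notation}
\newtheorem{cons}[subsubsection]{Construction}
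\numberwithin{equation}{section}

\begin{document}
\title{Density of convergent $F$-isocrystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective complex variety. We prove that, at almost every $p$-adic place of a model of $X$, the flat connections underlying convergent $F$-isocrystals are Zariski dense in Simpson's de Rham moduli space. This is a crystalline counterpart of the density conjecture of Esnault and Kerz. It extends to all the irreducible components of the moduli space the existence of Frobenius structures on rigid connections, due to Esnault and Groechenig. The proof treats Frobenius pullback as an analytic dynamical system, and combines the vanishing of traces on coherent cohomology with a quantitative Runge theorem.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Main results}

Convergent isocrystals in characteristic $p$ can be viewed as vector bundles on the convergent stack, and in \cite[\S 1.2]{DA26} D'Addezio proposes to study their moduli from this point of view. When the variety is projective and lifts to characteristic zero, they are flat connections on the generic fibre, subject to a transcendental condition on the radius of convergence. They are therefore points of Simpson's de Rham moduli space. The most important ones carry a Frobenius structure, since these have $\ell$-adic companions \cite{Abe18}, \cite{AE19}.

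\spa

In this article, we prove that at almost every prime these arithmetic points are Zariski dense in the whole moduli space.

\begin{defi}
Let $k$ be a finite field with $q$ elements, let $K=W(k)[\tfrac1p]$, and let $\mc X$ be a smooth projective scheme over $W(k)$. We write $\dR(\mc X_K,r)$ for the moduli space of semisimple flat connections of rank $r$ on $\mc X_K$. A $\overline K$-point $E$ is \textit{periodic} if it is a convergent isocrystal on $\mc X_k$ and $(F_q^n)^*E\simeq E$ for some $n\geq 1$. In other words, $E$ underlies a convergent $F$-isocrystal over a finite extension of $k$.
\end{defi}

\begin{theo}[see \S\ref{End:s}]\label{Main:t}
Let $X$ be a smooth connected projective complex variety and let $r\geq 1$. There exist a finitely generated subring $S\subseteq\C$ and a smooth projective model $\mc X$ of $X$ over $S$ with the following property. For every finite field $k$ and every ring homomorphism $S\to W(k)$, the periodic points are Zariski dense in $\dR(\mc X_K,r)$.
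\end{theo}

There is no assumption on the singularities of the moduli space, on its reducedness, or on the irreducibility of the connections. Over number fields the result takes the following form.

\begin{coro}\label{Main:c}
Let $X$ be a smooth projective geometrically connected variety over a number field and let $r\geq1$. For all but finitely many finite places $v$, the periodic points are Zariski dense in $\dR(X_v,r)$. In particular, every irreducible component contains a connection with a Frobenius structure at $v$, and the convergent isocrystals are not contained in any proper closed subset.
\end{coro}

For isolated points, the existence of a Frobenius structure is due to Esnault and Groechenig \cite{EG20}, \cite{EG23}, who obtain more precise results for rigid connections. Their arguments rest on the finiteness of the set of rigid objects. Theorem \ref{Main:t} is the analogue, for flat connections, of the weak density conjecture for arithmetic $\ell$-adic local systems of \cite{EK22}. On curves, Ducrohet and Mehta \cite{DM10} proved the density of Frobenius-periodic vector bundles modulo $p$. By contrast, local systems of geometric origin are not dense in general \cite{LL24}.

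\spa

Following a proposal of Deligne \cite{Del15}, Oh and Shimizu \cite{OS25} and Abe and Yu \cite{AY26} realised Frobenius pullback as an analytic endomorphism $V$ of an open part of the moduli space, the \textit{Verschiebung}. Abe and Yu proved that $V$ is \'etale, that its periodic points are non-degenerate, and that they are counted by a Lefschetz formula. That formula does not locate the periodic points, nor does it show that a given component contains one. We use their picture on a slightly larger domain, for which we include the proofs. For polarised endomorphisms of projective varieties, the density of periodic points is a theorem of Fakhruddin \cite{Fak03}. His proof spreads out the map and applies a theorem of Hrushovski. It is not available here, since $V$ is transcendental and its domain is not proper.

\spa

Our argument starts from a complex geometric fact, which is due to Hitchin when $X$ is a curve.

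\begin{theo}[Theorem \ref{Hitchin:t}]
Every irreducible component of the Dolbeault moduli space of $X$ has even dimension $2s$, and the fibres of the Hitchin map on it have dimension $s$.
\end{theo}

This provides a non-zero Koszul class $\eta$ in $H^s$ of a negative line bundle on the domain of $V$. We prove two statements about it. First, $\eta$ does not vanish on the closure of the periodic points (Proposition \ref{Trace:p}). Second, $\eta$ vanishes on every invariant subspace of dimension less than $2s$ (Proposition \ref{Small:p}). The first statement is inspired by the trace formulas of Dwork and Atiyah--Bott and by the use of top local cohomology in tight closure theory. The second is an auxiliary function argument in the style of transcendence theory. Each application of $V$ creates about $p^s$ independent sections, while an invariant subspace of dimension less than $2s$ has room for only about $p^{s-1}$ of them.

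\subsection{Further directions}
We do not treat small primes, nor varieties which do not lift. The lift is used in an essential way, through Theorem \ref{Hitchin:t}. One cannot replace the irreducible components by arbitrary Frobenius-stable subspaces. For an elliptic curve with supersingular reduction, a small disc of connections on the trivial line bundle is stable under a power of Frobenius, and it contains only one periodic point. It would be interesting to characterise the subvarieties in which periodic points are dense.

\subsection*{Overview of the paper}
In \S\ref{sec:hitchin} we study the Hitchin map over $\C$. In \S\ref{sec:V} we construct the Verschiebung and show that it is polarised (Proposition \ref{V:p}). In \S\ref{sec:runge} we prove the Runge theorem (Proposition \ref{Runge:p}) and deduce that $V$ permutes the irreducible components (Proposition \ref{Perm:p}). In \S\ref{sec:density} we prove the two statements on the Koszul class and conclude.

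\section{The Hitchin map in higher dimension}\label{sec:hitchin}
This section takes place over $\C$. We recall what we need of Simpson's theory and prove that the Hitchin fibres are half-dimensional.

\subsection{The Hodge moduli space}\label{Hodge:s}
Let $\Hod\to\A^1=\mr{Spec}\,\C[\tau]$ be the moduli space of semistable integrable $\tau$-connections of rank $r$ on $X$ with vanishing rational Chern classes. Its fibres at $1$ and $0$ are $\dR$ and $\Dol$. The group $\Gm$ acts by scaling the connection, and $\tau$ has weight one. We use the following results of \cite{Sim94} and \cite[\S 4 and Thm. 9.1]{Sim97}.
\begin{itemize}
\item The sheaves parametrised by $\Hod$ are locally free, and the Hitchin map $\chi\colon\Dol\to\bigoplus_{j=1}^rH^0(X,\mr{Sym}^j\Omega^1_X)$ is proper.
\item The space $\Dol$ is homeomorphic to the Betti moduli space, which is affine.
\item The map $\Hod\to \A^1$ is a product \'etale locally on the source, and is globally a topological product.
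\end{itemize}
Homeomorphisms of complex varieties preserve irreducible components \cite[Appendix]{GL83}. Hence the irreducible components of $\Hod$, with their reduced structure, have integral fibres over $\A^1$, and these are the irreducible components of the fibres of $\Hod$.

\spa

Fix a smooth complete intersection curve $\mc C\subseteq X$. Restriction to $\mc C$ preserves semistability. It is injective on the points of $\Hod$, by the non-abelian Hodge correspondence and the Lefschetz theorem. The pullback $L$ of the GIT polarisation is therefore ample on $\Hod$. It is $\Gm$-linearised, and on a family $\mc E$ it is given by
\begin{equation}\label{L:eq}
L=\det R\Gamma(\mc C,\mc E\otimes u)^{-1}.
\end{equation}
Here $u$ is a virtual bundle of positive rank on $\mc C$, whose product with any bundle of degree zero has Euler characteristic zero. We will freely replace $L$ with a power.

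\subsection{The dimension of the fibres}
The proof compares deformations of a spectral variety with its line bundles, as in the integrable systems of Donagi and Markman \cite{DoMa96}.

\begin{theo}\label{Hitchin:t}
Every irreducible component $Z$ of $\Dol$ has even dimension $2s$. The image $\chi(Z)$ and all the non-empty fibres of $\chi|_Z$ have dimension $s$.
\end{theo}
\begin{proof}
Write $d=\dim Z$ and $B=\chi(Z)$. Since $Z$ is homeomorphic to an affine variety of dimension $d$, we have $H_i(Z,\Q)=0$ for $i>d$. A projective subvariety of dimension $j$ has a non-zero class in $H_{2j}(Z,\Q)$, so all the fibres have dimension at most $d/2$. It is then enough to show that a general fibre has dimension at least $\dim B$.

\spa

For $b\in B$, let $\Sigma_b\subseteq T^*X$ be the reduced spectral variety, the common support of the Higgs bundles over $b$. Its components are finite and surjective over $X$. Over a dense smooth open of $B$, choose a simultaneous resolution $\widetilde\Sigma_b\to\Sigma_b$. After shrinking the open, the images
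$$U_b=\mr{Im}\bigl(H^1(\Sigma_b,\C)\to H^1(\widetilde\Sigma_b,\C)\bigr)$$
form a local system. Each $U_b$ is a Hodge substructure of weight one. Let $2g$ be its dimension.

We first show that $\dim B\leq g$. Let $\vartheta$ be the tautological form on $T^*X$. Holomorphic forms on smooth projective varieties are closed, so $d\vartheta$ vanishes on the smooth locus of every subvariety of $\Sigma_b$. By Stokes' theorem for semi-algebraic chains, $\vartheta$ has no period along a cycle which bounds in $\Sigma_b$. Thus $[\vartheta]\in U_b$. The Gauss--Manin derivative of $[\vartheta]$ along $v\in T_bB$ also lies in $U_b$. It is the class of the contraction $\iota_vd\vartheta$, which is a well-defined holomorphic form on $\widetilde\Sigma_b$ because $d\vartheta$ vanishes on the fibres. Over a small general open of $X$, the variety $\Sigma_b$ is the union of the graphs of $1$-forms $\alpha_i(b)$, and $b$ is the polynomial $\prod_i(T-\alpha_i(b))^{m_i}$. On the graph of $\alpha_i$ we have $\iota_vd\vartheta=\partial_v\alpha_i$. These forms cannot all vanish unless $v=0$. Hence $T_bB$ injects into $U_b^{1,0}$.

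\spa

We now show that a general fibre has dimension at least $g$. Let $E=\bigoplus E_i$ be a direct sum of stable Higgs bundles which lies over $b$ and on no component other than $Z$. View it as a coherent sheaf on $T^*X$. For $\gamma\in H^1(\Sigma_b,\C)$, let $E_\gamma$ be its twist by the local system $\exp(\gamma)$ on $\Sigma_b$. Locally on $X$ it is isomorphic to $E$, so it is a Higgs bundle over $b$. Twisting preserves Chern classes and identifies subobjects, so $E_\gamma$ is polystable. We get a holomorphic map from a neighbourhood of $0$ in $H^1(\Sigma_b,\C)$ to $\chi^{-1}(b)\cap Z$.

If $E_\gamma\simeq E_{\gamma'}$, each $(E_i)_{\gamma-\gamma'}$ is isomorphic to some $E_j$. Every component of $\widetilde\Sigma_b$ maps into the support of some $E_i$. Pulling back to it and taking determinants, we find that the image of $\gamma-\gamma'$ in $\mr{Pic}^0(\widetilde\Sigma_b)$ lies in a fixed finite set. The linear map $H^1(\Sigma_b,\C)\to H^1(\widetilde\Sigma_b,\calO)$ has rank $g$. Hence the fibres of $\gamma\mapsto E_\gamma$ have codimension at least $g$, as we wanted.
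\end{proof}

\section{The Verschiebung}\label{sec:V}
In this section we choose the model of Theorem \ref{Main:t}. We then construct the Verschiebung on a quasi-compact domain whose reduction is the Dolbeault moduli space, and we describe its image and its periodic points.

\subsection{Integral models}
\begin{cons}\label{Spread:c}
Put $w=r!$. We choose a subring $S\subseteq\C$, smooth over $\Z$, over which $X$, $\mc C$, $u$, $\Hod$, and its irreducible components are defined. After localising $S$ we may assume the following.
\begin{enumerate}
\item The scheme $\Hod$ is open and closed in Langer's moduli space of semistable $\tau$-connections over $S$ \cite[Thm. 1.1]{Lan21}, and it parametrises locally free sheaves. The map $\chi$ is proper. The bundle $L$ is very ample and is given by \eqref{L:eq}.
\item The unions of irreducible components of $\Hod$ are flat over $S[\tau]$. The irreducible components have geometrically integral fibres, and Theorem \ref{Hitchin:t} holds for their fibres at $\tau=0$.
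\item The scheme $\Hod$ is the quotient of a scheme $Q$, carrying an equivariant family $\mc E$, by a special linear group $G$. Both $Q$ and $\Hod$ are flat over $S[\tau]$, and $H^i(G,A)=0$ for $i>0$, where $A$ runs through the rings of the preimages of a finite affine covering of $\Hod$.
\item Every residue characteristic $p$ of $S$ satisfies $p>4w+1$ and, whenever $2s>0$ is the dimension of a component of $\dR$,
\begin{equation}\label{Large:eq}
N\coloneqq\left\lfloor\frac{p-2}{2s+2}\right\rfloor\geq1\qquad\text{and}\qquad\binom{N+s}{s}>(4pw+2)^{s-1}.
\end{equation}
\end{enumerate}
In (3), we take for $Q$ the closure of the locus $\tau\neq0$ in Simpson's parameter scheme. The vanishing holds because a finitely generated algebra over a Noetherian ring has no higher $G$-cohomology after inverting a suitable integer \cite[\S 5]{FvdK10}. By flatness and the regularity of $S[\tau]$, both the vanishing and the formation of the quotient are compatible with base change.
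\end{cons}

\begin{nota}\label{Base:n}
From now on we fix $S\to W(k)$. Let $O=\Z_p[\pi]$ with $\pi^{4w}=p$, and normalise $|p|=p^{-1}$. We regard the moduli schemes over $W(k)$ as $\Z_p$-schemes and we extend scalars to $O$, keeping the same names. Thus an $A$-point consists of a map $\iota\colon W(k)\to A$ and an object on $\mc X\otimes_\iota A$. Pullback along the absolute Frobenius of $\mc X_k$ then becomes an $O$-linear operation, which twists $\iota$ by an automorphism of $W(k)$.

Let $M$ be the analytification of $\dR[\tfrac1p]$. By points we mean classical points. For $0\neq\lambda\in O$, let $\mf M_\lambda$ be the $p$-adic completion of the fibre of $\Hod$ at $\tau=\lambda$. Its generic fibre $M_\lambda$ is a quasi-compact open of $M$, via $\nabla\mapsto\lambda\nabla$. We put
$$M^+=M_{p/\pi},\qquad M^-=M_{p/\pi^2},$$
and we define $\mf M^\pm$ in the same way. The special fibre of $\mf M^\pm$ is $M_{\mr{Dol},k}$, and $\chi^{-1}(0)$ is its \textit{nilpotent cone}.

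On $M_{\mr{Hod},k}$, the $j$-th coefficient of the characteristic polynomial of the $p$-curvature has weight $pj$. Raising its coordinates to the power $w/j$, for all $j$, we get a tuple $h$ of functions of weight $pw$. The map $(h,\tau)$ to affine space is proper \cite[\S 5]{Lan21}. For $i=1,2$, we define $M_1(\pi^i)\subseteq M_1$ by the condition $|h|\leq|\pi|^{iw}$, which only depends on $h$ modulo $p$.
\end{nota}

\subsection{The radius of convergence}
Let $E$ be a point of $M$. Choose \'etale coordinates $t_i$ at the generic point of the special fibre, and let $\mf F$ be the completed function field. Put $\partial=\sum\xi_i\partial_{t_i}$, where the $\xi_i$ are new constants endowed with the Gauss norm. We write $\rho(E)$ for the spectral norm of $\nabla_\partial$. The generic radius of convergence is $\rad(E)=|p|^{1/(p-1)}/\rho(E)$, and $E$ is convergent if and only if $\rad(E)=1$. For an arbitrary connection, these numbers only depend on its semisimplification.

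\begin{lemm}[cf. {\cite[Thm. 6.2.1]{AY26}}]\label{Radius:l}
\leavevmode
\begin{enumerate}
\item A point $E$ lies in $M_\lambda$ if and only if $\rho(E)\leq|\lambda|^{-1}$. If $|\lambda|<1$ and the inequality is strict, then $E$ specialises to the nilpotent cone.
\item For $i=1,2$, it lies in $M_1(\pi^i)$ if and only if $\rho(E)^p\leq|\pi|^i$.
\end{enumerate}
\end{lemm}
\begin{proof}
A point of $M_\lambda$ lifts to an integral point of $Q$ over a finite extension, which gives a lattice stable under $\lambda\nabla$. Hence $\rho(E)\leq|\lambda|^{-1}$. If the inequality is strict, $\lambda\nabla_\partial$ is topologically nilpotent. Conversely, suppose that $\rho(E)\leq|\lambda|^{-1}$. By the Christol--Dwork theorem \cite[Thm. 6.5.3]{Ked10}, the first $r$ iterates of a cyclic vector under $\lambda\nabla_\partial$ span a stable lattice. The commuting operators $\lambda\nabla_{\partial_{t_i}}$ are then power-bounded, so they preserve a lattice in $E\otimes\mf F$. The local sections of $E$ lying in this lattice form a coherent model stable under $\lambda\nabla$. By Langton's theorem for $\lambda$-connections \cite[\S 5]{Lan14} there is a semistable such model. This proves (1).

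For (2), we may assume $E\in M_1$. On a lattice $\Lambda$ we have $\nabla_\partial^p=\Psi+pD$, where $\Psi$ is a linear lift of the $p$-curvature and $\|D\|\leq1$. Let $\varepsilon$ be the maximum of $|\pi|^i$ and of the spectral radius of $\Psi$. After extending the constants, take $e$ of absolute value $\varepsilon$. For the norm defined by the lattice $\sum_{j<r}(\Psi/e)^j\Lambda$, we have $\|\Psi\|\leq\varepsilon$ and $\|pD\|\leq|p|\varepsilon^{1-r}<\varepsilon$. Hence $\rho(E)^p\leq\varepsilon$, with equality if $\varepsilon>|\pi|^i$. Finally, $\varepsilon=|\pi|^i$ if and only if the $j$-th coefficient of the characteristic polynomial of $\Psi$ has norm at most $|\pi|^{ij}$ for all $j$.
\end{proof}

The next lemma is a form of Frobenius descent, going back to Christol and Dwork. See \cite{Xu19} for an integral version.

\begin{lemm}\label{Descent:l}
Frobenius pullback is an equivalence from the connections with $\rad>|p|$ to those with $\rad>|p|^{1/p}$. It satisfies $\rad(F^*E)=\rad(E)^{1/p}$, that is, $\rho(F^*E)^p=|p|\rho(E)$.
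\end{lemm}
\begin{proof}
For $|p|\leq\varepsilon<1$ in $p^\Q$, the closed tube $\mc G_\varepsilon$ of radius $\varepsilon$ around the diagonal is a groupoid over the generic fibre of $\mc X$. For $\varepsilon=|p|^{1/p^m}$ it is the generic fibre of the groupoid which presents the convergent stack of level $m$ in \cite{DA26}. By the maximum principle, the Taylor series makes $E$ equivariant under $\mc G_\varepsilon$ if $\rad(E)>\varepsilon$. Conversely, an equivariant bundle is a connection with $\rad\geq\varepsilon$.

A local Frobenius lift is finite and faithfully flat, and it pulls $\mc G_\varepsilon$ back to $\mc G_{\varepsilon^{1/p}}$. By descent, it induces an equivalence between the corresponding categories of equivariant bundles. Two lifts are congruent modulo $p$, so these equivalences glue. We conclude by letting $\varepsilon$ vary.
\end{proof}

\subsection{The polarisation}
Since $p>4w+1$, the points of $M^+$ have $\rad>|p|$ and those of $M_1(\pi)$ have $\rad>|p|^{1/p}$. By Lemma \ref{Radius:l}, we have $M_1\subseteq M^-\subseteq M^+$.

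\begin{prop}\label{V:p}
Frobenius pullback defines an isomorphism $V\colon M^+\to M_1(\pi)$ which sends $M^-$ onto $M_1(\pi^2)$. After replacing $L$ with a power, $V^*L$ extends to line bundles on $\mf M^+$ and $\mf M^-$ whose reductions have the same degree as $L^p$ on every complete curve.
\end{prop}
\begin{proof}
Let $\lambda$ be $p/\pi$ or $p/\pi^2$, and let $\mf Q$ be the completed fibre of $Q$ at $\lambda$. The pullbacks of $\mc E$ along two Frobenius lifts differing by $p\delta$ are glued by
$$\sum_\alpha\frac{(p/\lambda)^{|\alpha|}}{\alpha!}\,\delta^\alpha(\lambda\nabla)^\alpha.$$
Since $|p/\lambda|<|p|^{1/(p-1)}$, this series converges and is the identity modulo $\pi$. We get an equivariant family $F^*\mc E$ of connections over $\mf Q$. Modulo $\pi$, its underlying bundle is the usual Frobenius pullback. Let $\mc L$ be the line bundle on $\mf Q$ attached to it by \eqref{L:eq}.

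The stable summands of a polystable Higgs bundle have degree zero on $\mc C$, and so do their Frobenius pullbacks. The stabilisers of the closed orbits of the special fibre therefore act trivially on $\mc L$. By geometric reductivity, a power of $\mc L/\pi$ has invariant generators locally on $M_{\mr{Dol},k}$. They lift to invariant generators over $\mf Q$ by Construction \ref{Spread:c}.(3). Thus, after passing to a power, $\mc L$ descends to $\mf M_\lambda$. Given a complete curve in $M_{\mr{Dol},k}$, Langton's theorem provides a family $\mc E'$ over a finite cover $T$ of it. By Riemann--Roch, the degree of $L$ on $T$ is $-\mr{rk}(u)\int_{\mc C\times T}\mr{ch}_2(\mc E')$. Frobenius pullback along $\mc C$ multiplies this number by $p$.

\spa

The family $F^*\mc E$ defines an invariant map from the generic fibre of $\mf Q$ to $M$. The pullbacks of the sections of $L$ are invariant, so they descend, and they define the morphism $V$ with $V^*L=\mc L$. By Lemmas \ref{Radius:l} and \ref{Descent:l}, it is a bijection on points onto $M_1(\pi)$, and $V^{-1}(M_1(\pi^2))=M^-$. By Luna's slice theorem, the completed local ring of $M$ at $E$ is the ring of $\mr{Aut}(E)$-invariants in the hull of the deformations of $E$ \cite[II, \S 10]{Sim94}. Lemma \ref{Descent:l} identifies the deformations of $E$ with those of $F^*E$. Hence $V$ is \'etale (cf. \cite[Thm. 7.1.1]{AY26}), and it is an isomorphism onto $M_1(\pi)$.
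\end{proof}

\subsection{Periodic points}
The following is the only place where we use the theory of weights.

\begin{prop}[cf. {\cite[\S 7.3]{AY26}}]\label{Reduced:p}
For $n\geq1$, the fixed scheme of $V^n$ on $M^-$ is finite and reduced. Its points are periodic connections.
\end{prop}
\begin{proof}
If $V^nE=E$, then $[k:\F_p]$ divides $n$, and $\rad(E)=\rad(E)^{1/p^n}$. So $E$ is convergent. To prove reducedness at $E$ we may replace $n$ with a multiple, and assume that $V^n$ fixes every irreducible summand of $E$. An irreducible convergent $F$-isocrystal on a smooth projective variety over a finite field is pure of weight zero after a constant twist \cite{Abe18}, \cite{AE19}. We may thus give $E$ a Frobenius structure which is pure of weight zero.

The tangent space to the hull of $E$ is $H^1_{\mr{dR}}(\mr{End}\,E)$. It agrees with convergent cohomology \cite[Thm. 0.6.6]{Ogu90}, so it is pure of weight one by \cite{Ked06} and Poincar\'e duality. The cotangent space of $M$ at $E$ has a $V^n$-stable filtration by subquotients of positive symmetric powers of the dual of this space. Hence $1$ is not an eigenvalue on it, and $E$ is a reduced isolated fixed point. Finiteness follows from quasi-compactness.
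\end{proof}

\section{Approximation by sections of bounded weight}\label{sec:runge}
We show that $V^{-1}$ multiplies weights by $p$, up to a controlled error. The exact constant implies that $V$ permutes the irreducible components. The size of the approximants will be used in \S\ref{Small:s}.

\subsection{A Runge theorem}
\begin{nota}
Let $\mc Z$ be a reduced union of irreducible components of $\Hod$. We write $Z$, $Z_\lambda$, $Z^\pm$, $\mf Z^\pm$, and $Z_1(\pi^i)$ for the corresponding subspaces, and $\bar Z$ for the special fibre of $\mf Z^\pm$. Sections of line bundles are normed by the lattices of integral sections, and $\|\cdot\|_\pm$ is the norm on $Z^\pm$. The letter $C$ denotes constants which may change from line to line.

Let $\Gamma_D(\mc Z,a)$ be the module of sections of $L^a$ of weight $D$ on the $p$-adic completion of $\mc Z$. Restricting to $\tau=\lambda$ and dividing by $\lambda^D$, such a section defines a section on $Z_\lambda$ of norm at most $|\lambda|^{-D}$. These agree for different $\lambda$, by analytic continuation along the $\Gm$-orbits. Multiplication by $\tau$ identifies $\Gamma_D$ with a submodule of $\Gamma_{D+1}$.

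The scheme $\mc Z/\pi$ is projective over an affine scheme, so $L^a$ is acyclic on it for $a\gg0$. In this case, a homogeneous $\F_p$-basis of $\Gamma(\bar Z,L^a)_{\leq D}$ lifts to a basis $(P_j)$ of $\Gamma_D(\mc Z,a)$. If $D_j$ is the weight of $P_j$, the sections $\lambda^{D_j}P_j$ are orthonormal on $Z_\lambda$ whenever $|\lambda|<1$. In particular,
\begin{equation}\label{Bernstein:eq}
\|P\|_-\geq|\pi|^D\|P\|_+\qquad\text{for }P\in\Gamma_D(\mc Z,a)[\tfrac1p].
\end{equation}
\end{nota}

\begin{prop}\label{Runge:p}
For $a\gg0$ there is a constant $C$ with the following property. For every $n\geq0$ and every section $\sigma$ of $L^a$ on $Z_1(\pi)$ of norm at most one, there exists
$$P\in\pi^{-wn}\,\Gamma_{pwn+C}(\mc Z,a)$$
such that $\sigma-P$ has norm at most $|\pi|^{wn}$ on $Z_1(\pi^2)$.
\end{prop}
\begin{proof}
Consider the homogeneous ideal sheaf $J=(\pi^{2w},h)$ on $\mc Z$ and its Rees algebra $\mc R=\bigoplus_iJ^i$. Since $p$ lies in $J^2\cap\pi J$, the functions $h$ define global sections of $J/J^2$ and of $J/\pi J$. Thus $\mc R/\pi$ is a coherent sheaf on the product of $\mc Z/\pi$ with an affine space. The same is true of $\mc K/\pi$, where $\mc K$ is the kernel of the surjection
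$$\mc R\to\calO_{\{\tau=1\}}[h/\pi^w],\qquad x\in J^i\mapsto x/\pi^{wi}.$$
The completion of the target is a model of $Z_1(\pi)$. By Serre vanishing, for $a\gg0$ the completions of $\mc K\otimes L^a$ and of all the $J^i\otimes L^a$ are acyclic. We can therefore write $\sigma$ as a convergent sum
$$\sigma=\sum_{i\geq0}\pi^{-wi}\sigma_i,$$
where $\sigma_i$ is a section of the completion of $J^i\otimes L^a$.

The zero scheme of $J$ is projective over $(O/\pi^{2w})[\tau]$. Hence $\bigoplus_i\Gamma(J^i/J^{i+1}\otimes L^a)$ is finitely generated over the algebra generated by $\tau$ and by the classes of $\pi^{2w}$ and $h$ in $J/J^2$. These classes have weights $0$ and $pw$. So $\Gamma(J^i/J^{i+1}\otimes L^a)$ is generated over $O[\tau]$ by elements of weight at most $pwi+C$. By acyclicity, these lift to homogeneous sections of the completion of $J^i\otimes L^a$. For $i<n$, we deduce that $\sigma_i$ is congruent modulo $J^n$ to a section whose restriction to $\tau=1$ is some $P_i\in\Gamma_{pwn+C}(\mc Z,a)$.

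Put $P=\sum_{i<n}\pi^{-wi}P_i$. Sections of $J^i\otimes L^a$ have norm at most $|\pi|^{2wi}$ on $Z_1(\pi^2)$, which gives the estimate.
\end{proof}

\subsection{Irreducible components}
If $\mc Z$ is irreducible, then so is $Z^+$, because $\bar Z$ is integral. These are the irreducible components of $M^+$. As $V$ is an open immersion, it maps each of them into a unique component, which has the same dimension.

\begin{prop}\label{Perm:p}
The resulting self-map of the set of irreducible components is bijective.
\end{prop}
\begin{proof}
Let $\mc Z$ be a union of components with $Z$ of pure dimension $2s$, and put
$$d_{\mc Z}(a,D)=\dim_{\F_p}\Gamma(\bar Z,L^a)_{\leq D}.$$
By Theorem \ref{Hitchin:t}, $\bar Z$ is projective over a graded polynomial ring in $s$ variables, with fibres of dimension $s$. Hence $d_{\mc Z}(a,D)\sim c(a)D^s$ as $D\to\infty$, where $c(a)$ is a fixed multiple of the Hilbert polynomial of the generic fibre for $a\gg0$. So $c(a)\sim\deg(\mc Z)a^s$, for a positive number $\deg(\mc Z)$ which is additive over the components.

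\spa

Now let $\mc Z$ be irreducible and let $\mc Z'$ be the union of the components mapping to it, so that $V\colon Z'^+\to Z_1(\pi)$ is an isomorphism. Fix a rational $\varepsilon\in(0,1)$. Take $a$ large and divisible, and put $a'=(p-\varepsilon)a$. By Proposition \ref{V:p}, the bundle $V^*L^a\otimes L^{-a'}$ is a large power of a bundle with ample reduction. It thus has a section $b$ on $Z'^+$ which is non-zero on every component. Multiplication by $b$ is an injective map of coherent sheaves, so it is bounded below on $Z'^-$. By \eqref{Bernstein:eq}, for $\sigma\in\Gamma_D(\mc Z',a')[\tfrac1p]$ we have
$$\|b\sigma\|_+\leq C\|\sigma\|_+,\qquad\|b\sigma\|_-\geq C^{-1}|\pi|^D\|\sigma\|_+.$$
View $b\sigma$ as a section of $L^a$ on $Z_1(\pi)$. Apply Proposition \ref{Runge:p} as $\sigma$ runs through an orthonormal basis, with $wn-D$ large but bounded. This defines a linear map
$$\Gamma_D(\mc Z',a')[\tfrac1p]\to\Gamma_{pD+C}(\mc Z,a)[\tfrac1p],$$
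which is injective by the two inequalities. Hence $d_{\mc Z'}(a',D)\leq d_{\mc Z}(a,pD+C)$. Letting $D\to\infty$, then $a\to\infty$, and then $\varepsilon\to0$, we get $\deg(\mc Z')\leq\deg(\mc Z)$.

Summing over the components of dimension $2s$, the two sides have the same total. All the inequalities are thus equalities. In particular $\mc Z'$ is never empty, so the map is surjective.
\end{proof}

\begin{coro}\label{Runge:c}
Let $\mc Z$ be a union of components which is stable under this permutation. For $a\gg0$ there is a constant $C$ with the following property. If $D,R\geq0$ and $\sigma\in\Gamma(Z^+,V^*L^a)$ satisfies $\|\sigma\|_+\leq p^D$, there exists $P\in\Gamma(Z^+,L^a)$ with
$$\|V^*P-\sigma\|_-\leq p^{-R},\qquad\log_p\|P\|_+\leq(4pw+1)(D+R)+C.$$
\end{coro}
\begin{proof}
The map $V\colon Z^+\to Z_1(\pi)$ is an isomorphism and $|\pi|^w=p^{-1/4}$. We rescale $\sigma$ and apply Proposition \ref{Runge:p} with $n=4(D+R)+O(1)$. The elements of $\pi^{-wn}\Gamma_{pwn+C}$ have norm at most $p^{pwn+C}$ on $Z^+$.
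\end{proof}

\section{Density}\label{sec:density}
We now prove the main theorem. After introducing the Koszul classes, we show that they survive on the closure of the periodic points (Proposition \ref{Trace:p}) and that they vanish on smaller invariant subspaces (Proposition \ref{Small:p}).

\subsection{Koszul classes}
\begin{nota}\label{Cycle:n}
Until \S\ref{End:s}, we let $\mc Z$ be the union of the components in one cycle of the permutation, and we assume that $\dim Z=2s>0$. We write $\mc N\subseteq\bar Z$ for the nilpotent cone, which is projective of dimension $s$. By Lemma \ref{Radius:l}, $Z^-$ lies in the tube of $\mc N$ in $\mf Z^+$, and $Z_1$ lies in the tube of $\mc N$ in $\mf Z^-$. We put
$$\mc A=V^*L\otimes L^{-1},\qquad H(\mc F)=H^s(Z^-,\mc F).$$

We say that $V^*L^i\otimes L^{-j}$ is \textit{positive} if $pi>j$. By Proposition \ref{V:p}, it then has models on $\mf Z^\pm$ with ample reduction. As $\bar Z$ is projective over an affine scheme, Serre's theorems apply: the twist of a coherent sheaf on $Z^\pm$ by a large power of a positive bundle is globally generated and acyclic. A tuple of $s+1$ sections of a positive bundle on $\mf Z^+$ is \textit{admissible} if it has no common zero on $\mc N$. It then has none on $Z^-$. Every positive bundle has a power with an admissible tuple.
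\end{nota}

\begin{cons}
Let $g=(g_0,\dots,g_s)$ be sections of a line bundle $\mc B$ without common zeros on $Z^-$. For $\alpha\in\Z_{>0}^{s+1}$, let $[g^{-\alpha}]\in H(\mc B^{-|\alpha|})$ be the pullback of the corresponding monomial class on $\mathbb P^s$. Thus $g^\beta[g^{-\alpha}]$ equals $[g^{\beta-\alpha}]$ if $\beta_j<\alpha_j$ for all $j$, and it vanishes otherwise. The \textit{Koszul classes} of $g$ are
$$\eta_m(g)=[g_0^{-m}\cdots g_s^{-m}]\in H(\mc B^{-(s+1)m}).$$
We have $V^*\eta_m(g)=\eta_m(V^*g)$.
\end{cons}

\begin{lemm}\label{Gen:l}
Let $\mc F$ be a coherent sheaf on $Z^-$ such that $\mc F\otimes\mc B^{im}$ is acyclic for $1\leq i\leq s$. Then every class in $H(\mc F)$ is of the form $t\,\eta_m(g)$ with $t\in\Gamma(Z^-,\mc F\otimes\mc B^{(s+1)m})$.
\end{lemm}
\begin{proof}
The Koszul complex of $g_0^m,\dots,g_s^m$ is locally split exact. It gives an exact sequence starting with $\mc F$ and ending with $\mc F\otimes\mc B^{(s+1)m}$, whose intermediate terms are acyclic. The connecting map is thus surjective, and up to sign it is multiplication by $\eta_m(g)$.
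\end{proof}

\begin{lemm}\label{NonZero:l}
If $f$ is an admissible tuple of sections of $L$, then $\eta_m(f)\neq0$ for $m\gg0$.
\end{lemm}
\begin{proof}
By Lemma \ref{Gen:l}, it is enough to find a line bundle $\mc L$ with $H(\mc L)\neq0$. Theorem \ref{Hitchin:t} gives a proper map $\varphi\colon\bar Z\to\A^s$ with fibres of dimension $s$. In particular, coherent cohomology on $\bar Z$ vanishes above degree $s$. Take $\mc L=L^{-b}$, and let $h^i$ be the dimension of its $H^i$ on the generic fibre of $\varphi$. By duality, $h^s$ grows like $b^s$ and $h^{s-1}=O(b^{s-1})$. We may thus assume $h^s>h^{s-1}$.

A suitable $p$-power of $\varphi$ lifts to a proper map from $\mf Z^-/\pi^n$ to $\A^s_{O/\pi^n}$. We measure lengths at the generic point of the target, and we divide them by the degree of that power map. By d\'evissage, the length of $H_n=H^s(\mf Z^-/\pi^n,\mc L)$ is at least $n(h^s-h^{s-1})$. Suppose that $H(\mc L)=0$. By the open mapping theorem, $H^s(\mf Z^-,\mc L)$ is killed by some $\pi^c$, and so is its quotient $H_n$. Since $H_n/\pi=H^s(\bar Z,\mc L)$, the length of $H_n$ is at most $c\,h^s$. This is absurd for large $n$.
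\end{proof}

For a closed analytic subspace $Y\subseteq Z^+$, put $Y^-=Y\cap Z^-$. \v Cech complexes endow the cohomology of $Y^-$ with seminorms, which are well defined up to equivalence. We recall that over a discretely valued field all Banach spaces are orthonormalisable and all closed subspaces are complemented. We refer to \cite{Ser62} for the theory of compact operators.

\begin{lemm}\label{Compact:l}
Suppose that $V(Y)\subseteq Y$, and let $\mc L$ be a line bundle on $Y^-$. Then $V^*\colon H^s(Y^-,\mc L)\to H^s(Y^-,V^*\mc L)$ is compact on the separated quotients. If $t\in\Gamma(Y^-,\mc L\otimes V^*\mc L^{-1})$, a class of seminorm zero which is fixed by $tV^*$ is zero.
\end{lemm}
\begin{proof}
The image of $V$ lies in $Z_1$, which specialises to the proper scheme $\mc N$. It is therefore relatively compact in $Z^-$, and the restriction from $Y^-$ to $Y\cap Z_1$ is compact on suitable \v Cech complexes. This gives the first claim. Refinements of affinoid coverings induce continuous homotopy equivalences, because bounded acyclic complexes of Banach spaces split. So $tV^*$ is induced by a compact endomorphism $T$ of a \v Cech complex. By Riesz theory, this complex is the topological direct sum of a finite-dimensional complex and of a complex on which $1-T$ is invertible. A fixed class comes from the first summand, on whose cohomology the seminorm is a norm.
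\end{proof}

\subsection{The vanishing of traces}
The Koszul class is fixed by operators of the form $tV^*$. The point of the next proof is that their traces vanish, in degree $s$ alone, as soon as $t$ vanishes at the periodic points.

\begin{prop}\label{Trace:p}
Let $Y$ be the smallest closed analytic subspace of $Z^+$ containing the periodic points of $V$, and let $f$ be an admissible tuple of sections of $L$. For $m\gg0$, the restriction of $\eta_m(f)$ to $Y^-$ is non-zero.
\end{prop}
\begin{proof}
Take $m$ large, put $\mu=(s+1)m$ and $\eta=\eta_m(f)$, and suppose that $\eta$ vanishes on $Y^-$. Then it comes from $H(\mc I\otimes L^{-\mu})$, where $\mc I$ is the ideal of $Y$. Since $p>s+1$, Lemma \ref{Gen:l} applies to this sheaf and to the tuple $V^*f$. It gives $t\in\Gamma(Z^-,\mc I\otimes\mc A^\mu)$ with
$$tV^*\eta=\eta.$$
By Lemmas \ref{NonZero:l} and \ref{Compact:l}, the compact operator $T=tV^*$ has the eigenvalue $1$ on the separated quotient of $H(L^{-\mu})$. We will show that $\mr{tr}(T^n)=0$ for all $n\geq1$. The Fredholm determinant of $T$ is then equal to $1$, which is a contradiction.

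\spa

The expression $\mr{tr}(t_1V^*t_2V^*\cdots t_nV^*)$ is continuous and multilinear in the $t_i$. It thus defines a continuous linear form $\ell$ on $\Gamma\bigl((Z^-)^n,(\mc A^\mu)^{\boxtimes n}\bigr)$. Let $(x_j)$ be sections of $L$ defining a projective embedding, and let $z_i$ be the projections of $(Z^-)^n$, indexed by $i\in\Z/n$. The sections
$$e^i_{jl}=x_j(Vz_i)\,x_l(z_{i+1})-x_l(Vz_i)\,x_j(z_{i+1})$$
cut out the fixed scheme $\Phi$ of $V^n$. The form $\ell$ kills their multiples. For $i<n$, this is because the operator $V^*(x_j)\circ V^*\circ x_l=V^*\circ x_jx_l$ is symmetric in $j$ and $l$. For $i=n$, the same argument applies after using the cyclic invariance of the trace.

By Proposition \ref{Reduced:p}, the scheme $\Phi$ is finite and reduced. Hence $t^{\boxtimes n}$ vanishes on it. It remains to see that $t^{\boxtimes n}$ is a sum of global multiples of the $e^i_{jl}$. Consider their Koszul complex, twisted by $(\mc A^\mu)^{\boxtimes n}$. Its terms are sums of exterior products of bundles $\mc A^\mu\otimes V^*L^{-a}\otimes L^{-b}$, with $a,b\geq0$ bounded independently of $n$ and $m$. These bundles are acyclic because $m$ is large, and so are their exterior products by the K\"unneth formula. The homology sheaves are supported on $\Phi$, so they are acyclic too. By descending induction, the boundaries and the cycles of the complex are acyclic. Thus every global section in the image of the last differential is the image of a global section. We conclude that $\mr{tr}(T^n)=\ell(t^{\boxtimes n})=0$.
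\end{proof}

\subsection{Invariant subspaces of small dimension}\label{Small:s}
Let $Y\subseteq Z^+$ be a closed analytic subspace with $V(Y)\subseteq Y$ and $\dim Y<2s$. After replacing $L$ with a power, we can choose an admissible tuple $f$ of sections of $L$ such that
\begin{equation}\label{Adapted:eq}
\dim\bigl(Y\cap\{f_1=\dots=f_s=0\}\bigr)\leq s-1.
\end{equation}
Indeed, it suffices to add to $f_1,\dots,f_s$, one after the other, general sections divisible by $\pi$. We write $\eta_m$ for $\eta_m(f)$ and for its restriction to $Y^-$.

\begin{lemm}\label{Slice:l}
Fix $a,m\geq1$. There is a constant $C$ such that, for every $D\geq1$, the classes
$$P\eta_m\in H^s(Y^-,L^{a-(s+1)m}),\qquad P\in\Gamma(Z^+,L^a),\quad\|P\|_+\leq1,$$
lie within distance $p^{-D}$ of a vector subspace of dimension at most $CD^{s-1}$.
\end{lemm}
\begin{proof}
Let $\mf S\subseteq\mf Z^+$ be the flat closure of the subspace of $Y$ defined by $f_1^m,\dots,f_s^m$. Since $f_0$ does not vanish on the projective scheme $\mf S\cap\mc N$, this scheme is finite. The completion of $\mf S$ along it is the formal spectrum of a complete semilocal ring $A$, possibly zero. By \eqref{Adapted:eq}, $A$ is finite over $O[[y_1,\dots,y_e]]$ for some $e\leq s-1$.

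The opens $U_j=Y^-\cap\{|f_j|=1\}$ cover $Y^-$. The part of $Y\cap\{|f_0|=1\}$ lying in the tube of $\mc N$ is an increasing union of affinoids. Let $U$ be one of them which contains $U_0$. To $\phi\in\calO(U)$ we attach the class of the \v Cech cocycle
$$\phi f_0^a/(f_0\cdots f_s)^m.$$
This map is continuous and sends $P/f_0^a$ to $P\eta_m$. If $\phi$ is divisible by $(f_j/f_0)^m$ with $j\geq1$, the cocycle extends to $\bigcap_{i\neq j}U_i$ and is a coboundary. So the map factors through the affinoid algebra $A'=\calO(U)/((f_j/f_0)^m)_{j\geq1}$.

If $\|P\|_+\leq1$, then $P/f_0^a$ lies in the image of $A\to A'$. This image is bounded and the $y_i$ are topologically nilpotent in $A'$. Expand $P/f_0^a$ on a finite set of generators of $A$ over $O[[y]]$. Discarding the monomials in $y$ of degree larger than $CD$ changes the class by at most $p^{-D}$, and $O(D^e)$ terms remain.
\end{proof}

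\begin{prop}\label{Small:p}
The class $\eta_a$ vanishes on $Y^-$ for infinitely many $a$.
\end{prop}
\begin{proof}
Let $g$ be an admissible tuple of sections of some $\mc A^e$, and let $N$ be as in \eqref{Large:eq}. Take $b\gg0$ and put
$$a=Neb,\qquad m=2a,\qquad\mu=(s+1)m,\qquad\eta=\eta_m.$$
Let $\Delta$ be the set of $\alpha\in\Z_{\geq0}^{s+1}$ with $|\alpha|=N$. For $\alpha\in\Delta$, put $c_\alpha=g^{b\alpha}\in\Gamma(Z^+,\mc A^a)$.

\spa

\textit{Step 1: a dual system.} The bundles $\mc A^i\otimes L^{-2(s+1)N}$ are positive for $i\geq1$. By Lemma \ref{Gen:l}, we can write $\eta=v\,\eta_b(g)$ on $Z^-$ for some section $v$. For $\beta\in\Delta$, put
$$\xi_\beta=v\,[g^{-b\beta-(b,\dots,b)}]\in H(L^{-\mu}\otimes\mc A^{-a}).$$
Since $|\alpha|=|\beta|$, we have $c_\alpha\xi_\beta=\delta_{\alpha\beta}\eta$. Next,
$$L^{-\mu}\otimes\mc A^{-a}\otimes V^*L^{im}=(V^*L^{2i-1}\otimes L^{-2s-1})^a$$
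is a large power of a positive bundle for $i\geq1$. By Lemma \ref{Gen:l} again, $\xi_\beta=t_\beta V^*\eta$ for some $t_\beta\in\Gamma(Z^-,\mc A^{\mu-a})$. Therefore
\begin{equation}\label{Dual:eq}
t_\beta\,c_\alpha\,V^*\eta=\delta_{\alpha\beta}\,\eta.
\end{equation}
We consider the bounded operators $\Theta_\beta=t_\beta V^*$ on $H^s(Y^-,L^{a-\mu})$.

\spa

\textit{Step 2: auxiliary sections.} Fix $n\geq1$ and put $R=n^2$. In what follows, the constants do not depend on $n$. For every word $I$ of length at most $n$ in the alphabet $\Delta$, we construct a section $P_I\in\Gamma(Z^+,L^a)$. We start with $P_\emptyset=f_0^a$. The product $P_Ic_\alpha$ is a section of $V^*L^a$, so Corollary \ref{Runge:c} provides $P_{I\alpha}$ with
$$\|V^*P_{I\alpha}-P_Ic_\alpha\|_-\leq p^{-R}.$$
By induction, the same corollary gives
\begin{equation}\label{Growth:eq}
\log_p\|P_I\|_+\leq C(4pw+2)^nR.
\end{equation}
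By \eqref{Dual:eq}, the class $\Theta_\beta(P_{I\alpha}\eta)$ differs from $\delta_{\alpha\beta}P_I\eta$ by a class of seminorm at most $Cp^{-R}$. For $J=(\beta_1,\dots,\beta_n)$, write $\Theta_J=\Theta_{\beta_1}\cdots\Theta_{\beta_n}$. We obtain, for all words $I$ and $J$ of length $n$,
\begin{equation}\label{Orth:eq}
\|\Theta_J(P_I\eta)-\delta_{IJ}f_0^a\eta\|\leq C^np^{-R}.
\end{equation}

\spa

\textit{Step 3: counting.} By \eqref{Growth:eq} and Lemma \ref{Slice:l}, the classes $P_I\eta$ lie within distance $p^{-R}$ of a subspace of dimension at most
$$C\,(4pw+2)^{n(s-1)}R^{s-1}.$$
There are $\binom{N+s}{s}^n$ words of length $n$. By \eqref{Large:eq}, this is larger than the dimension above when $n\gg0$. Hence there are $\lambda_I\in O$, with $\lambda_J=1$ for some $J$, such that $\|\sum_I\lambda_IP_I\eta\|\leq p^{-R}$. Applying $\Theta_J$ and \eqref{Orth:eq}, we get
$$\|f_0^a\eta\|\leq C^np^{-n^2}.$$
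Letting $n\to\infty$, we see that $f_0^a\eta$ has seminorm zero on $Y^-$. The same then holds for $\eta_a=(f_0\cdots f_s)^a\eta$. Finally, Lemma \ref{Gen:l} shows that $\eta_a$ is fixed by an operator $tV^*$, since $p>s+1$ and $a$ is large. By Lemma \ref{Compact:l}, it vanishes on $Y^-$.
\end{proof}

\subsection{End of the proof}\label{End:s}
We obtain density even for the analytic Zariski topology.

\begin{theo}\label{Analytic:t}
In the situation of Construction \ref{Spread:c} and Notation \ref{Base:n}, every closed analytic subset of $M^+$ containing the periodic points of $V$ is equal to $M^+$.
\end{theo}
\begin{proof}
By Proposition \ref{Perm:p}, we may work with the union $Z^+$ of the components in one cycle. If it has dimension zero, it is a finite set permuted by $V$, and we are done. Otherwise, we are in the situation of Notation \ref{Cycle:n}.

Let $Y\subseteq Z^+$ be the closure of the periodic points. Since $V^{-1}(Y)$ is closed and contains them, we have $V(Y)\subseteq Y$. As $V$ is an open immersion, if $Y$ contains one component of the cycle it contains the next one. Hence either $Y=Z^+$ or $\dim Y<2s$. In the second case, choose $f$ as in \eqref{Adapted:eq}. The class $\eta_m(f)$ is non-zero on $Y^-$ for all large $m$ by Proposition \ref{Trace:p}, and it is zero for infinitely many $m$ by Proposition \ref{Small:p}. This is absurd.
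\end{proof}

\begin{proof}[Proof of Theorem \ref{Main:t} and Corollary \ref{Main:c}]
Take $S$ as in Construction \ref{Spread:c}. The open $M^+$ meets every irreducible component of $M$, and the periodic points of $V$ are periodic connections by Proposition \ref{Reduced:p}. Theorem \ref{Analytic:t} thus implies that the periodic connections are Zariski dense in $\dR(\mc X_K,r)$.

If $X$ is defined over a number field, we can take for $S$ a localisation of the ring of integers of a finite extension. Almost all places are unramified in this extension, and periodicity is insensitive to finite unramified extensions of $K$. The corollary follows.
\end{proof}

\begin{thebibliography}{FvdK10}
\bibitem[Abe18]{Abe18} T. Abe, Langlands correspondence for isocrystals and the existence of crystalline companions for curves, \emph{J. Amer. Math. Soc.} \textbf{31} (2018).
\bibitem[AE19]{AE19} T. Abe and H. Esnault, A Lefschetz theorem for overconvergent isocrystals with Frobenius structure, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{52} (2019).
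\bibitem[AY26]{AY26} T. Abe and H. Yu, \emph{A Lefschetz fixed-point formula for moduli of isocrystals}, arXiv:2612.37293 (2026).
\bibitem[D'A26]{DA26} M. D'Addezio, \emph{The convergent stack}, arXiv preprint (2026).
\bibitem[Del15]{Del15} P. Deligne, Comptage de faisceaux $l$-adiques, \emph{Ast\'erisque} \textbf{369} (2015).
\bibitem[DoM96]{DoMa96} R. Donagi and E. Markman, Spectral covers, algebraically completely integrable, Hamiltonian systems, and moduli of bundles, in Lecture Notes in Math. \textbf{1620}, Springer, 1996.
\bibitem[DuM10]{DM10} L. Ducrohet and V. B. Mehta, Density of vector bundles periodic under the action of Frobenius, \emph{Bull. Sci. Math.} \textbf{134} (2010).
\bibitem[EG20]{EG20} H. Esnault and M. Groechenig, Rigid connections and $F$-isocrystals, \emph{Acta Math.} \textbf{225} (2020).
\bibitem[EG23]{EG23} H. Esnault and M. Groechenig, \emph{Cristallinity of rigid flat connections revisited}, arXiv:2309.15949 (2023).
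\bibitem[EK22]{EK22} H. Esnault and M. Kerz, Density of arithmetic representations of function fields, \emph{\'Epijournal G\'eom. Alg\'ebrique} \textbf{6} (2022).
\bibitem[Fak03]{Fak03} N. Fakhruddin, Questions on self maps of algebraic varieties, \emph{J. Ramanujan Math. Soc.} \textbf{18} (2003).
\bibitem[FvdK10]{FvdK10} V. Franjou and W. van der Kallen, Power reductivity over an arbitrary base, \emph{Doc. Math.}, Extra Volume Suslin (2010), 171--195.
\bibitem[GL83]{GL83} Y.-N. Gau and J. Lipman, Differential invariance of multiplicity on analytic varieties, \emph{Invent. Math.} \textbf{73} (1983).
\bibitem[Ked06]{Ked06} K. S. Kedlaya, Fourier transforms and $p$-adic ``Weil II'', \emph{Compos. Math.} \textbf{142} (2006).
\bibitem[Ked10]{Ked10} K. S. Kedlaya, \emph{$p$-adic differential equations}, Cambridge University Press, 2010.
\bibitem[Lan14]{Lan14} A. Langer, Semistable modules over Lie algebroids in positive characteristic, \emph{Doc. Math.} \textbf{19} (2014).
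\bibitem[Lan21]{Lan21} A. Langer, \emph{Moduli spaces of semistable modules over Lie algebroids}, arXiv:2107.03128 (2021).
\bibitem[LL24]{LL24} A. Landesman and D. Litt, Geometric local systems on very general curves and isomonodromy, \emph{J. Amer. Math. Soc.} \textbf{37} (2024).
\bibitem[Ogu90]{Ogu90} A. Ogus, The convergent topos in characteristic $p$, in \emph{The Grothendieck Festschrift, Vol. III}, Birkh\"auser, 1990, 133--162.
\bibitem[OS25]{OS25} G. Oh and K. Shimizu, \emph{Moduli stacks of crystals and isocrystals}, arXiv:2504.14801 (2025).
\bibitem[Ser62]{Ser62} J.-P. Serre, Endomorphismes compl\`etement continus des espaces de Banach $p$-adiques, \emph{Publ. Math. IH\'ES} \textbf{12} (1962).
\bibitem[Sim94]{Sim94} C. Simpson, Moduli of representations of the fundamental group of a smooth projective variety I, II, \emph{Publ. Math. IH\'ES} \textbf{79} and \textbf{80} (1994).
\bibitem[Sim97]{Sim97} C. Simpson, The Hodge filtration on nonabelian cohomology, in \emph{Algebraic geometry, Santa Cruz 1995}, Proc. Sympos. Pure Math. \textbf{62}, Part 2, 1997.
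\bibitem[Xu19]{Xu19} D. Xu, Lifting the Cartier transform of Ogus--Vologodsky modulo $p^n$, \emph{M\'em. Soc. Math. Fr.} \textbf{163} (2019).
\end{thebibliography}
\end{document}
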